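\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Dirac masses in the Keller--Segel model]{Maximal blowup rate and formation of Dirac masses in the higher-dimensional Keller--Segel model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study singularities of the parabolic-elliptic Keller--Segel system in $\R^d$, $d\ge3$, without any symmetry assumption. For every solution whose maximum grows at most like some power of $1/(T-t)$, we prove the sharp bound $\|\nabla v(t)\|_2^2\le C(T-t)^{-(d-2)/d}$. This rate is reached if and only if a Dirac mass forms at time $T$. Every such mass is assembled at the scale $(T-t)^{1/d}$. Outside a set of times of logarithmic density zero the collapse is asymptotically self-similar, and its profiles are central configurations of Newtonian gravitation.
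\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Cauchy problem for the Keller--Segel model in dimensions $d\ge 3$,
\begin{align}
u_t-\Delta u+\nabla\cdot(u\nabla v)&=0, && x\in\R^d,\ t>0,\label{equ}\\
\Delta v+u&=0, && x\in\R^d,\ t>0,\label{eqv}\\
u(x,0)&=u_0(x).\label{ini}
\end{align}
The function $u$ is a density of cells, or of self-gravitating Brownian particles. Its Newtonian potential $v$ is the concentration of the attractant. Throughout the paper
\begin{equation}\label{data}
0\le u_0\in L^\infty(\R^d),\qquad \int u_0\dd x=1,\qquad I_0=\int|x|^2u_0\dd x<\infty.
\end{equation}
The normalization costs nothing, because the scaling $\lambda^2u(\lambda x,\lambda^2t)$ multiplies the mass by $\lambda^{2-d}$.

We ask how much mass a small ball can hold at a given time before blowup, and how a point mass can be created. Theorem \ref{local} relates the local concentration of a solution to the length of time for which it can remain of moderate size. For singularities with an arbitrary polynomial growth rate, Theorem \ref{rate} then gives the optimal bound on the growth of the energy and the scale of every collapse to a Dirac mass. Theorem \ref{self} identifies the profiles. The point of these results is that nothing is assumed about symmetry, about the blowup set, or about closeness to a known solution.

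Local criteria for blowup of nonradial solutions in the plane were given by Biler, Cie\'slak, Karch and Zienkiewicz \cite{BCKZ}. Their method of truncated moments uses the boundedness of the symmetrized interaction kernel. For $d\ge3$ that kernel is as singular as $|x-y|^{2-d}$, and the available criteria involve global moments \cite{CPZ,BK} or symmetry \cite{BKZ,BZ}.

The singularities also change with the dimension. In two dimensions each blowup point carries a Dirac mass \cite{SS}. For $d\ge3$ there are singularities which carry no mass \cite{SW,CS,HQSW}, and nonradial singularities of several kinds have recently been constructed \cite{HNS,BDPM,CNNZ}. The one known way of creating a point mass at the first blowup time is the implosion of a thin spherical shell of radius comparable to $(T-t)^{1/d}$. It was discovered by Herrero, Medina and Vel\'azquez \cite{HMV}, see also \cite{BCKSV}, and constructed rigorously by Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN}. Point masses appearing after blowup in radial solutions are studied in \cite{F}. We show that the exponent $1/d$ is universal, and that the shell saturates a general a priori estimate. For the nonlinear Schr\"odinger equation, an upper bound saturated by collapsing rings was proved for radial solutions by Merle, Rapha\"el and Szeftel \cite{MRS}.

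\section{Statement of results}

Under assumption \eqref{data}, problem \eqref{equ}--\eqref{ini} has a unique maximal solution
$$u\in\mathcal C([0,T);L^1(\R^d))\cap L^\infty_{\rm loc}([0,T);L^\infty(\R^d)).$$
It has mass one. For $t>0$ it is positive and smooth, with bounded derivatives. If $T<\infty$, then $\|u(t)\|_\infty\to\infty$ as $t\to T$. We refer to \cite{CPZ,B} for this standard theory. Concentration will be measured by the energy
$$E(t)=\int u(x,t)v(x,t)\dd x=\|\nabla v(t)\|_2^2 .$$

The first result holds for all solutions. Note that the exponent $a$ in it can be as small as we wish.

\begin{theorem}\label{local}
(i) For each $a\in(0,\frac14]$ there is $C=C(d,a)$ such that, for $0\le t_0<t_1<T$,
\begin{equation}\label{apriori}
E(t_0)\le C\Big((t_1-t_0)^{-\frac{d-2}{d}}+\sup_{t_0\le t\le t_1}\|u(t)\|_\infty^a+1+I_0+t_1\Big).
\end{equation}

\noindent(ii) Let $m\in(0,1]$ and $N\ge2$. There are $C_*=C_*(d,N)$ and $R_0=R_0(d,N,m,I_0)>0$ with the following property. Suppose that
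$$\int_{\{|x-x_0|<R\}}u_0\dd x\ge m\qquad\text{for some } x_0\in\R^d\text{ and }R\le R_0 .$$
Then, not later than at time $C_*m^{-2d/(d-2)}R^d$, the solution blows up or its maximum exceeds $R^{-N}$.
\end{theorem}

We say that the blowup is {\em of finite order} if $T<\infty$ and
\begin{equation}\label{order}
\sup_{0<t<T}\,(T-t)^N\|u(t)\|_\infty<\infty\qquad\text{for some }N\ge1 .
\end{equation}
Type I blowup is the case $N=1$. As far as we know, every singular solution constructed so far for $d\ge3$, of type I or of type II, obeys a bound of this form. Below, $W_2$ is the quadratic Wasserstein distance.

\begin{theorem}\label{rate}
Assume \eqref{order}.

\noindent(i) We have
\begin{equation}\label{upper}
\limsup_{t\to T}\,(T-t)^{\frac{d-2}{d}}E(t)\le C(d,N),
\end{equation}
and there is a probability measure $\mu$ such that $W_2(u(t),\mu)=O\big((T-t)^{1/d}\big)$.

\noindent(ii) If $\mu$ has an atom, then $\liminf_{t\to T}(T-t)^{\frac{d-2}{d}}E(t)>0$. If $\mu$ has no atoms, then $(T-t)^{\frac{d-2}{d}}E(t)\to0$.

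\noindent(iii) There is $C$ such that, for all $t$ close to $T$, all $x_0\in\R^d$ and all $R>0$,
\begin{equation}\label{scale}
\mu(\{x_0\})-CR^{-2}\le\int_{\{|x-x_0|<R(T-t)^{1/d}\}}u(x,t)\dd x\le CR^{\frac{d-2}{2}} .
\end{equation}

\noindent(iv) If $d=3$, then $\int_0^t\|v(t')\|_\infty^4\dd t'=O\big((T-t)^{-1/3}\big)$.
\end{theorem}

\begin{remark}
The shells of \cite[Theorem 1.1]{CGMN} issue from an exponentially localized profile and its small radial perturbations. They satisfy \eqref{order} with $N=2(d-1)/d$ and create an atom. Hence the exponents of $T-t$ in Theorem \ref{rate} cannot be improved. For comparison, the second moment identity $\frac{\rm d}{{\rm d}t}\int|x|^2u\dd x=2d-(d-2)E$ shows only that $E$ is integrable on $(0,T)$. For a solution of mass $M$, the right-hand side of \eqref{upper} becomes $C(d,N)M^{1+2/d}$.
\end{remark}

\begin{remark}
For $d=3$ the critical Morrey norm
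$$\|u\|_{M^{3/2}}=\sup_{x,R}R^{-1}\int_{\{|y-x|<R\}}u\dd y$$
does not exceed $4\pi\|v\|_\infty$. By (iv), its growth is at most $(T-t)^{-1/3}$ in the sense of $L^4$ averages in time. By \eqref{scale}, it grows at least this fast when an atom forms.
\end{remark}

Estimate \eqref{scale} shows that the mass of an atom neither lags behind the scale $(T-t)^{1/d}$ nor runs ahead of it. To describe what happens at that scale, put
\begin{equation}\label{U}
U(y,t)=(T-t)\,u\big(x_0+(T-t)^{1/d}y,\,t\big).
\end{equation}
Let $\sigma_d$ be the area of the unit sphere in $\R^d$. A finite positive measure $\nu$ of finite Newtonian energy is called a {\em central configuration} if
\begin{equation}\label{central}
\frac1{2\sigma_d}\iint\frac{(y-z)\cdot(\zeta(y)-\zeta(z))}{|y-z|^d}\dd\nu(y)\dd\nu(z)=\frac1d\int y\cdot\zeta(y)\dd\nu(y)
\end{equation}
for all $\zeta\in\mathcal C_c^\infty(\R^d;\R^d)$. This is the weak form of the statement that the gravitational field of $\nu$ equals $-y/d$ on $\nu$.

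\begin{theorem}\label{self}
Assume \eqref{order}, and let $\mu$ be as in Theorem \ref{rate}.

\noindent(i) There is a set $\mathcal Z\subset(0,T)$ of logarithmic density zero, that is,
$$\int_{\mathcal Z\cap(0,t)}\frac{{\rm d}t'}{T-t'}=o\big(|\log(T-t)|\big)\qquad\text{as }t\to T,$$
with the following property. Let $\mu(\{x_0\})=m>0$, and let $t_n\to T$ with $t_n\notin\mathcal Z$. Then a subsequence of $U(\cdot,t_n)$ converges vaguely to a central configuration $\nu$. The mass of $\nu$ is exactly $m$, and $\nu$ vanishes on sets of Hausdorff dimension at most $d-2$.

\noindent(ii) Suppose in addition that, for some $\kappa>0$,
\begin{equation}\label{q}
q(r):=\mu\otimes\mu\big(\{0<|x-y|\le r\}\big)=O(r^\kappa)\qquad\text{as }r\to0 .
\end{equation}
Then (i) holds with $\mathcal Z=\emptyset$, and $(T-t)^{\frac{d-2}{d}}E(t)$ has a limit as $t\to T$.
\end{theorem}

\begin{remark}
Condition \eqref{q} holds, for instance, if $\mu$ is the sum of finitely many atoms and a function in $L^p$ with $p>1$. The uniform measure of mass $m$ on the sphere of radius $(dm/2\sigma_d)^{1/d}$ is a central configuration, and this is the radius found in \cite{CGMN}. Lebesgue measure on a ball centered at the origin is another example.
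\end{remark}

\begin{remark}
We have not been able to remove hypothesis \eqref{order}. Our estimates leave room for a singularity whose energy is carried by filaments thinner than every power of $T-t$. We also do not prove that $\nu$ is independent of the sequence $t_n$, and we do not determine which central configurations occur.
\end{remark}

The proofs rest on an inequality between the energy and its dissipation, Lemma \ref{loj}. To get it, we perform around each point $x$ the computation behind the monotonicity formula of Weiss \cite{We}, with a free homogeneity $a$ as in \cite{GP}. We then integrate in $x$ against $u$. The one term without a sign cancels by symmetrization, in the spirit of Melnikov's identity for the Cauchy kernel \cite{Me}. The passage from this inequality to the length of trajectories follows the classical argument of {\L}ojasiewicz. Theorem \ref{self} is modelled on Sundman's theory of total collisions, see \cite{Wi}, and on the work of Giga and Kohn \cite{GK}.

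\section{Notation and preliminaries}

We write $\|\cdot\|_p$ for the norm of $L^p(\R^d)$ and $B(x,r)$ for open balls. The domain of integration is $\R^d$ unless another one is shown. The letters $C$ and $c$ stand for positive constants whose values may change. Vague convergence means convergence against continuous functions with compact support. We have
$$v(x)=\int k(|x-y|)u(y)\dd y,\qquad k(r)=\frac{r^{2-d}}{(d-2)\sigma_d}.$$
Set
$$b=\nabla v-\nabla\log u,\quad D=\int u|b|^2\dd x,\quad S=\int u\log u\dd x,\quad H=\tfrac12E-S .$$
Then \eqref{equ} reads $u_t+\nabla\cdot(ub)=0$, and $-H$ is the free energy. On compact subintervals of $[0,T)$ the drift $\nabla v$ is bounded, and the usual free energy identity holds: $H$ is locally absolutely continuous on $(0,T)$, and
\begin{equation}\label{H}
H'=D\qquad\text{a.e. in }(0,T).
\end{equation}

\begin{lemma}\label{basic}
For $0<t<T$, $x_0\in\R^d$, $r>0$ and $\xi\in\mathcal C_c^\infty(\R^d;\R^d)$ we have
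\begin{gather}
-I_0-2dt-\tfrac d2\log\pi\le S(t)\le\log\|u(t)\|_\infty,\label{S}\\
\Big(\int_{B(x_0,r)}u\dd x\Big)^2\le C(d)\,r^{d-2}E,\label{ball}\\
\int u\,b\cdot\xi\dd x=\int u\,\nabla\cdot\xi\dd x-\frac1{2\sigma_d}\iint\frac{(x-y)\cdot(\xi(x)-\xi(y))}{|x-y|^d}u(x)u(y)\dd x\dd y .\label{virial}
\end{gather}
Inequality \eqref{ball} holds at $t=0$ as well.
\end{lemma}

\begin{proof}
The upper bound in \eqref{S} holds because $u$ has mass one. For the lower bound, use $\int u\log(u/g)\dd x\ge0$ with $g=\pi^{-d/2}{\rm e}^{-|x|^2}$, together with $\int|x|^2u\dd x\le I_0+2dt$. For \eqref{ball}, note that $k(|x-y|)\ge k(2r)$ when $x,y\in B(x_0,r)$. Identity \eqref{virial} follows from $ub=u\nabla v-\nabla u$. We symmetrize the first term in $x$ and $y$, and integrate the second by parts.
\end{proof}

The field $b$ is smooth for $0<t<T$, and $\int u|b|\dd x\le D^{1/2}$ is locally integrable in time. The representation formula for the continuity equation \cite[Proposition 8.1.8]{AGS} therefore gives the following.

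\begin{lemma}\label{flow}
Fix $t_*\in(0,T)$ and let $\PP=u(x,t_*)\dd x$. For $\PP$-almost every $x$, the solution of $\partial_tX_t=b(X_t,t)$, $X_{t_*}=x$, exists on $[t_*,T)$. The law of $X_t$ under $\PP$ is $u(x,t)\dd x$.
\end{lemma}

\section{Concentration and dissipation}

This section contains the proof of Theorem \ref{local}. In the three lemmas below we fix $a\in(0,\frac14]$ and a time $t\in(0,T)$ at which $D<\infty$. We drop $t$ from the notation and put $\Lambda=\|u\|_\infty$. Constants depend only on $d$ and $a$. Define
$$
Q(x)=\int\frac{\big|(x-y)\cdot\nabla v(y)-a\,(v(x)-v(y))\big|^2}{|x-y|^{d+2a}}\dd y .
$$
This quantity measures how far $v(x)-v(\cdot)$ is from being homogeneous of degree $a$ around $x$.

\begin{lemma}\label{weiss}
For every $x\in\R^d$,
\begin{multline}\label{id}
(d-2+2a)\,Q(x)+a\int\frac{v(x)-v(y)}{|x-y|^{d-2+2a}}\,u(y)\dd y\\
=\int\frac{2(1-a)+(x-y)\cdot b(y)}{|x-y|^{d-2+2a}}\,u(y)\dd y .
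\end{multline}
\end{lemma}

\begin{proof}
Let $w(y)=v(x)-v(y)$, so that $\Delta w=u$. Write $y=x+r\theta$ with $|\theta|=1$, and set $z=\log r$ and $w=r^a\phi(z,\theta)$. Then $rw_r-aw=r^a\phi_z$ and
$$\Delta w=r^{a-2}\big(\phi_{zz}+(d-2+2a)\phi_z+a(a+d-2)\phi+\Delta_\theta\phi\big).$$
Since ${\rm d}y=r^d\dd z\dd\theta$, we have
\begin{equation}\label{Qphi}
Q(x)=\int_\R\int_{\mathbb S^{d-1}}\phi_z^2\dd\theta\dd z .
\end{equation}
Multiplying $\Delta w=u$ by $(rw_r-aw)r^{2-d-2a}$ and integrating over an annulus gives
$$
\int_{\{z_0<z<z_1\}}\frac{rw_r-aw}{r^{d-2+2a}}\,u\dd y=(d-2+2a)\int_{z_0}^{z_1}\!\!\int_{\mathbb S^{d-1}}\phi_z^2\dd\theta\dd z+J(z_1)-J(z_0),
$$
where
$$J(z)=\frac12\int_{\mathbb S^{d-1}}\big(\phi_z^2+a(a+d-2)\phi^2-|\nabla_\theta\phi|^2\big)\dd\theta .$$
We have $|J|\le Cr^{-2a}\int_{\mathbb S^{d-1}}(w^2+r^2|\nabla v|^2)\dd\theta$. As $\nabla v$ is bounded, $J=O(r^{2-2a})$ when $r\to0$. As $w$ is bounded and $\nabla v\in L^2$, also $J\to0$ along some sequence $r\to\infty$. The integral on the left converges absolutely over $\R^d$. Hence
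$$
(d-2+2a)\,Q(x)=\int\frac{(x-y)\cdot\nabla v(y)-a\,(v(x)-v(y))}{|x-y|^{d-2+2a}}\,u(y)\dd y .
$$
Now insert $u\nabla v=ub+\nabla u$. Here $\nabla u\in L^1\cap L^\infty$, because $D<\infty$. An integration by parts yields
$$\int\frac{(x-y)\cdot\nabla u(y)}{|x-y|^{d-2+2a}}\dd y=2(1-a)\int\frac{u(y)}{|x-y|^{d-2+2a}}\dd y,$$
and \eqref{id} follows.
\end{proof}

Next we show that $Q$ controls the potential, and also the part of the potential produced at short distances.

\begin{lemma}\label{lower}
Let $p=2+\frac{2a}{d-2}$. For all $x\in\R^d$, $\ell>0$ and $\rho\in(0,1]$,
\begin{gather}
v(x)^p\le C\,Q(x),\label{vp}\\
\int_{B(x,\rho\ell)}k(|x-y|)u(y)\dd y\le C\rho^{a/2}\big(v(x)+\ell^aQ(x)^{1/2}\big).\label{near}
\end{gather}
\end{lemma}

\begin{proof}
Let $h(r)$ be the mean of $v(x)-v(\cdot)$ over $\partial B(x,r)$. By Newton's theorem,
$$h(r)=\int\big(k(|x-y|)-k(r)\big)_+u(y)\dd y,$$
so that $v(x)-k(r)\le h(r)\le v(x)$. The function $r^{-a}h(r)$ is the spherical mean of $\phi$. By \eqref{Qphi} and the Cauchy--Schwarz inequality,
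\begin{equation}\label{h}
r^{-a}h(r)\le r_1^{-a}v(x)+\Big(\sigma_d^{-1}Q(x)\log\frac{r_1}r\Big)^{1/2}\qquad\text{for }0<r<r_1 .
\end{equation}

Choose $r$ with $k(r)=v(x)/2$, and $r_1=4^{1/a}r$. Then $h(r)\ge v(x)/2$, and \eqref{h} gives $r^{-a}v(x)\le CQ(x)^{1/2}$. Since $r=c\,v(x)^{-1/(d-2)}$, this is \eqref{vp}.

Inequality \eqref{near} is trivial for $\rho>\frac14$. For $\rho\le\frac14$, its left-hand side is at most $2h(2\rho\ell)$, because $k(2\rho\ell)\le\frac12k(|x-y|)$ in $B(x,\rho\ell)$. Apply \eqref{h} with $r=2\rho\ell$ and $r_1=\ell$, and use $\rho^{a}|\log\rho|^{1/2}\le C\rho^{a/2}$.
\end{proof}

The following inequalities are the main tool of the paper.

\begin{lemma}\label{loj}
We have
\begin{equation}\label{ED}
E\le C\Big(1+\Lambda^a+D^{\frac{d-2}{2d-2}}\Big).
\end{equation}
For all $\ell,\rho\in(0,1]$,
\begin{equation}\label{small}
\ell^{d-2}\iint_{\{|x-y|<\rho\ell\}}\frac{u(x)u(y)}{|x-y|^{d-2}}\dd x\dd y\le C\rho^{a/2}\big(1+\ell^{d-2}\Lambda^a+\ell^{2d-2}D\big).
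\end{equation}
If $d=3$, then moreover
\begin{equation}\label{vD}
\|v\|_\infty\le C\big(1+\Lambda^a+D^{1/4}\big).
\end{equation}
\end{lemma}

\begin{proof}
Splitting the integral at $|x-y|=\Lambda^{-1/2}$, we get
\begin{equation}\label{P}
\int\frac{u(y)}{|x-y|^{d-2+2a}}\dd y\le C\Lambda^a\big(1+v(x)\big).
\end{equation}
Let $\vartheta=\frac{d-3+2a}{d-2}\in(0,1)$. Since $u$ has mass one, Jensen's inequality gives
\begin{equation}\label{Z}
\int\frac{u(x)}{|x-y|^{d-3+2a}}\dd x\le C\,v(y)^\vartheta .
\end{equation}

Multiply \eqref{id} by $u(x)$ and integrate in $x$. The term
$$\iint\frac{v(x)-v(y)}{|x-y|^{d-2+2a}}\,u(x)u(y)\dd x\dd y$$
converges absolutely by \eqref{P}, and it vanishes because its integrand is antisymmetric. Put $\cQ=\int uQ\dd x$. By \eqref{P}, \eqref{Z} and the Cauchy--Schwarz inequality,
$$\cQ\le C\Lambda^a(1+E)+CD^{1/2}\Big(\int u\,v^{2\vartheta}\dd x\Big)^{1/2}<\infty .$$
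By \eqref{vp} and H\"older's inequality, $E\le C\cQ^{1/p}$ and $\int uv^{2\vartheta}\dd x\le C\cQ^{2\vartheta/p}$. Thus
$$\cQ\le C\Lambda^a\big(1+\cQ^{1/p}\big)+CD^{1/2}\cQ^{\vartheta/p}.$$
We have $p>2$ and $p-\vartheta=\frac{d-1}{d-2}$, so Young's inequality leads to
\begin{equation}\label{QD}
\cQ\le C\Big(1+\Lambda^{2a}+D^{\frac{d-2+a}{d-1}}\Big).
\end{equation}
Together with $E\le C\cQ^{1/p}$, this proves \eqref{ED}.

By \eqref{near}, the left-hand side of \eqref{small} is at most
$$C\rho^{a/2}\big(\ell^{d-2}E+\ell^{d-2+a}\cQ^{1/2}\big).$$
When \eqref{ED} and \eqref{QD} are inserted here, the quantity $\ell^{2d-2}D$ appears with the exponents $\frac{d-2}{2d-2}$ and $\frac{d-2+a}{2d-2}$. Both are less than one, and \eqref{small} follows.

Finally, let $d=3$. The function $v$ is continuous and tends to zero at infinity, so it attains its maximum $V$ at some point $x$. There the second term in \eqref{id} is nonnegative. Since $4a\le1$, Jensen's inequality gives $\int u(y)|x-y|^{-4a}\dd y\le CV^{4a}$. Hence, by \eqref{id}, \eqref{vp} and \eqref{P},
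$$V^{2+2a}\le C\Lambda^a(1+V)+CD^{1/2}V^{2a}.$$
If $V\ge1$, this implies $V^2\le C\Lambda^aV+CD^{1/2}$, which gives \eqref{vD}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{local}.}
(i) Since $E$ is continuous on $[0,T)$, we may assume $t_0>0$. Now let $\Lambda=\sup_{[t_0,t_1]}\|u(t)\|_\infty$. By \eqref{S} and \eqref{ED},
$$H\le A+CD^{\frac{d-2}{2d-2}}\quad\text{a.e. in }(t_0,t_1),\qquad A=C(1+\Lambda^a+I_0+t_1).$$
Suppose that $f=H-A$ is positive at $t_0$. By \eqref{H}, it stays positive and satisfies $f'\ge cf^{1+\frac d{d-2}}$ on $(t_0,t_1)$. Integration gives $f(t_0)^{-\frac d{d-2}}\ge c(t_1-t_0)$. So in any case
$$H(t_0)\le A+C(t_1-t_0)^{-\frac{d-2}d}.$$
Since $E=2H+2S$ and $S\le\log\Lambda\le\Lambda^a/a$, we obtain \eqref{apriori}.

(ii) Let $t_1=C_*m^{-2d/(d-2)}R^d$. Suppose that $t_1<T$ and $\|u(t)\|_\infty\le R^{-N}$ on $[0,t_1]$. By \eqref{ball} and \eqref{apriori} with $a=\frac1{2N}$,
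$$m^2R^{2-d}\le C\Big(C_*^{-\frac{d-2}d}m^2R^{2-d}+R^{-1/2}+1+I_0+t_1\Big).$$
This is false if $C_*$ is chosen large and then $R$ is small.\qed

\section{Formation of Dirac masses}

We now prove Theorems \ref{rate} and \ref{self}, in three steps. First we estimate the length of the trajectories and deduce Theorem \ref{rate}. Then we rescale each trajectory around its own endpoint and obtain an almost monotone quantity. Finally we pass to the limit.

Assume \eqref{order} and fix $a=\frac1{2dN}$. We use the variables
$$\ell=(T-t)^{1/d},\qquad s=-\log(T-t),\qquad\cD=\ell^{2d-2}D,$$
and regard functions of $t$ also as functions of $s$. A dot denotes ${\rm d}/{\rm d}s$. Note that ${\rm d}t=\ell^d\dd s$ and $\dot\ell=-\ell/d$. We consider only $t\ge t_*$, that is $s\ge s_*$, with $t_*$ close to $T$. From now on constants may depend on the solution. By \eqref{order} and \eqref{S},
\begin{equation}\label{lot}
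\|u(t)\|_\infty^a\le C\ell^{-1/2},\qquad -C\le S\le C|\log\ell| .
\end{equation}

Let $\Pi\subset\R^d\times\R^d$ be a Borel set and $\rho\in(0,1]$. Splitting $\Pi$ at the distances $\rho\ell$ and $\ell/\rho$, and using \eqref{small}, we get
\begin{multline}\label{split}
\ell^{d-2}\iint_\Pi\frac{u(x)u(y)}{|x-y|^{d-2}}\dd x\dd y\\
\le C\rho^{a/2}(1+\cD)+\rho^{2-d}\iint_{\Pi\cap\{|x-y|\le\ell/\rho\}}u(x)u(y)\dd x\dd y .
\end{multline}

\subsection*{Step 1. The rate and the scale}\

\noindent{\bf Proof of Theorem \ref{rate}.}
Apply \eqref{apriori} with $t_0=t$ and $t_1=(t+T)/2$. By \eqref{lot}, all terms on the right except the first are $o(\ell^{2-d})$. This proves \eqref{upper}. In particular $|H|\le C\ell^{2-d}$, and \eqref{H} yields
\begin{equation}\label{Dint}
\int_s^{s+1}\cD\dd s'\le\ell(s)^{d-2}\big(H(s+1)-H(s)\big)\le C .
\end{equation}

Let $X_t$ be as in Lemma \ref{flow}. Denote by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ the norm and the scalar product of $L^2(\PP;\R^d)$. Then $\|\partial_tX_t\|=D^{1/2}$, and by \eqref{Dint}
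$$\int_t^TD^{1/2}\dd t'=\int_s^\infty{\rm e}^{-s'/d}\,\cD^{1/2}\dd s'\le C\ell .$$
So $X_t$ has a limit $X_T$ in $L^2(\PP)$, and
\begin{equation}\label{Y}
Y=\frac{X_t-X_T}{\ell}\qquad\text{satisfies}\qquad\|Y\|\le C .
\end{equation}
Let $\mu$ be the law of $X_T$. Then $W_2(u(t),\mu)\le C\ell$, which completes (i).

The integral in \eqref{scale} is at least $\PP(X_T=x_0)-\PP(|Y|\ge R)$, so the lower bound follows from \eqref{Y} and Chebyshev's inequality. The upper bound follows from \eqref{ball} and \eqref{upper}. This proves (iii).

If $\mu$ has an atom, then the lower bound in \eqref{scale} with a large fixed $R$, together with \eqref{ball}, gives $E\ge c\ell^{2-d}$. Suppose that $\mu$ has no atoms. Then $\mu\otimes\mu$ vanishes on the diagonal. Hence, for $\Pi=\R^d\times\R^d$ and fixed $\rho$, the last integral in \eqref{split} tends to zero as $t\to T$. Using \eqref{Dint} and then letting $\rho\to0$, we get
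$$\int_s^{s+1}\ell^{d-2}E\dd s'\to0\qquad\text{as }s\to\infty .$$
Since $H$ is nondecreasing, \eqref{lot} implies $E(s)\le E(s')+C|\log\ell(s)|$ for $s\le s'\le s+1$. Therefore $\ell^{d-2}E\to0$, and (ii) is proved.

For $d=3$, \eqref{vD} and \eqref{lot} give $\|v\|_\infty^4\le C\big((T-t)^{-2/3}+D\big)$ for a.e.\ $t>t_*$. Now (iv) follows from $\int_{t_*}^tD\dd t'=H(t)-H(t_*)\le C\ell^{-1}$.\qed

\subsection*{Step 2. An almost monotone quantity}\

Define
$$e=\ell^{d-2}H,\qquad L=e+\frac1{2d}\|Y\|^2,\qquad G=\ell^{d-1}b(X_t,t).$$
By Step 1, the functions $e$ and $L$ are bounded. They are locally absolutely continuous, and for a.e.\ $s$
\begin{equation}\label{ode}
\|G\|^2=\cD,\qquad\dot Y=G+\frac1dY,\qquad\dot e=\|G\|^2-\frac{d-2}d\,e .
\end{equation}
With $q$ defined as in \eqref{q}, put
$$\omega(s)=q\big(\sqrt\ell\,\big)+\sqrt\ell .$$
For every finite measure $\mu$ we have $q(r)\to0$ as $r\to0$. Hence $\omega$ decreases to zero, whether or not the decay assumed in \eqref{q} holds.

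\begin{lemma}\label{mono}
Let $\beta=\frac a{16(d-1)}$. For almost all sufficiently large $s$,
\begin{equation}\label{Lmono}
\dot L\ge\frac34\|\dot Y\|^2-C\omega^\beta(1+\cD).
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{ode} we compute
$$\dot L=\|\dot Y\|^2-\frac1d\big(\langle G,Y\rangle+(d-2)e\big).$$
For any $\Xi\in L^2(\PP;\R^d)$, the relation $G=\dot Y-Y/d$ gives
\begin{align*}
\langle G,Y-\Xi\rangle&=\langle\dot Y,Y-\Xi\rangle-\frac1d\|Y-\Xi\|^2-\frac1d\langle\Xi,Y-\Xi\rangle\\
&\le\frac d4\|\dot Y\|^2-\frac1d\langle\Xi,Y-\Xi\rangle .
\end{align*}
Consequently,
\begin{equation}\label{L1}
\dot L\ge\frac34\|\dot Y\|^2+\frac1{d^2}\langle\Xi,Y-\Xi\rangle-\frac1d\big(\langle G,\Xi\rangle+(d-2)e\big).
\end{equation}

{\it Choice of $\Xi$.} Fix a large $s$ and put
$$\delta=\omega^{1/8}<1,\qquad R=\delta^{-1},\qquad\rho=\delta^{\frac1{d-1}} .$$
Then $1/\rho\le R\le\ell^{-1/16}$, so we may assume $4R\ell\le\sqrt\ell$. Let $\mathcal A$ be the finite, possibly empty, set of atoms of $\mu$ of mass at least $\delta$. Distinct points of $\mathcal A$ are more than $\sqrt\ell$ apart, for otherwise $\delta^2\le q(\sqrt\ell)\le\delta^8$. Thus the balls $B(z,2R\ell)$, $z\in\mathcal A$, are disjoint.

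Fix $\chi\in\mathcal C_c^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on $\overline B(0,1)$, and let
$$\xi(x)=\sum_{z\in\mathcal A}(x-z)\,\chi\Big(\frac{x-z}{R\ell}\Big),\qquad\Xi=\frac{\xi(X_t)}\ell .$$
Then $|\nabla\xi|\le C$ and $|\Xi|\le2R$.

{\it The second term in \eqref{L1}.} Let $\mathcal B$ be the event that $X_t\in B(z,2R\ell)$ and $X_T\ne z$ for some $z\in\mathcal A$. On $\mathcal B$, either $|X_t-X_T|>\sqrt\ell/2$, or $0<|X_T-z|\le\sqrt\ell$ for some $z\in\mathcal A$. The first event has probability at most $C\ell$, by \eqref{Y}. The second has probability at most $q(\sqrt\ell)/\delta$. Hence $\PP(\mathcal B)\le C\delta^7$.

Outside $\mathcal B$, the vector $\Xi$ is $Y$ multiplied by a number in $[0,1]$, so $\Xi\cdot(Y-\Xi)\ge0$ there. It follows that
\begin{equation}\label{L2}
\langle\Xi,Y-\Xi\rangle\ge-2R\,\|Y\|\,\PP(\mathcal B)^{1/2}-4R^2\,\PP(\mathcal B)\ge-C\delta .
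\end{equation}

{\it The third term in \eqref{L1}.} We have $\langle G,\Xi\rangle=\ell^{d-2}\int ub\cdot\xi\dd x$. So, by \eqref{virial},
\begin{multline*}
\langle G,\Xi\rangle+(d-2)e=\ell^{d-2}\Big(\int u\,\nabla\cdot\xi\dd x-(d-2)S\Big)\\
+\frac{\ell^{d-2}}{2\sigma_d}\iint\frac{|x-y|^2-(x-y)\cdot(\xi(x)-\xi(y))}{|x-y|^d}\,u(x)u(y)\dd x\dd y .
\end{multline*}
By \eqref{lot}, the first term on the right is at most $C\ell^{d-2}\le C\delta$. The kernel in the second term is at most $C|x-y|^{2-d}$. It vanishes when $x$ and $y$ lie in the same ball $\overline B(z,R\ell)$ with $z\in\mathcal A$. Let $\Pi$ be the set of all other pairs. We claim that
\begin{equation}\label{pairs}
\iint_{\Pi\cap\{|x-y|\le\ell/\rho\}}u(x)u(y)\dd x\dd y\le C\delta .
\end{equation}

To see this, let $\widetilde X$ be an independent copy of the trajectory $X$, with the corresponding $\widetilde Y$. The integral in \eqref{pairs} is the probability that $(X_t,\widetilde X_t)\in\Pi$ and $|X_t-\widetilde X_t|\le\ell/\rho$. At the cost of probability $CR^{-2}$ we may assume $|Y|,|\widetilde Y|\le R$. Then $|X_T-\widetilde X_T|\le3R\ell\le\sqrt\ell$. The case $X_T\ne\widetilde X_T$ contributes at most $q(\sqrt\ell)$. If $X_T=\widetilde X_T=z$, then $X_t,\widetilde X_t\in\overline B(z,R\ell)$, so $z\notin\mathcal A$ by the definition of $\Pi$. This case contributes at most $\sum_{z\notin\mathcal A}\mu(\{z\})^2\le\delta$. This proves \eqref{pairs}.

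Since $\rho^{2-d}\delta=\rho$, estimates \eqref{split} and \eqref{pairs} give
\begin{equation}\label{L3}
\langle G,\Xi\rangle+(d-2)e\le C\rho^{a/2}(1+\cD).
\end{equation}
Finally, $\delta\le\rho^{a/2}=\omega^\beta$, so \eqref{Lmono} follows from \eqref{L1}, \eqref{L2} and \eqref{L3}.
\end{proof}

\subsection*{Step 3. Self-similar profiles}\

\noindent{\bf Proof of Theorem \ref{self}.}
Increase $s_*$ so that Lemma \ref{mono} applies for $s\ge s_*$, and integrate \eqref{Lmono}. Since $L$ is bounded and $\omega$ decreases, \eqref{Dint} gives
\begin{equation}\label{cesaro}
\int_{s_*}^{s_*+n}\|\dot Y\|^2\dd s\le C+C\sum_{j=0}^{n-1}\omega(s_*+j)^\beta=o(n)\qquad\text{as }n\to\infty .
\end{equation}
Hence the Ces\`aro means of the nonnegative function
$$g(s)=\int_s^{s+1}\|\dot Y\|^2\dd s'$$
tend to zero. By the Koopman--von Neumann lemma, $g(s)\to0$ as $s\to\infty$ outside a set of density zero. Let $\mathcal Z$ be the corresponding set of times $t$. If \eqref{q} holds, then $\omega$ decays exponentially in $s$ and the sums in \eqref{cesaro} are bounded. In that case $g(s)\to0$ without exception, and we take $\mathcal Z=\emptyset$.

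{\it Compactness.} Let $\mu(\{x_0\})=m>0$ and $\Omega=\{X_T=x_0\}$. The measure $U(y,t)\dd y$ is the law of $Z=(X_t-x_0)/\ell$. On $\Omega$ we have $Z=Y$. Since $X_t\to X_T$ in probability,
\begin{equation}\label{escape}
\PP\big(\{|Z|\le R\}\setminus\Omega\big)\to0\qquad\text{as }t\to T,\text{ for each }R>0 .
\end{equation}
Let $\nu_s$ be the image under $Y(s)$ of the restriction of $\PP$ to $\Omega$. By \eqref{escape}, $U\dd y-\nu_s\to0$ vaguely. The measures $\nu_s$ have mass $m$, and their second moments are bounded by \eqref{Y}.

Let $t_n\to T$ with $t_n\notin\mathcal Z$, so that $g(s_n)\to0$. Along a subsequence, $\nu_{s_n}$ converges narrowly to a measure $\nu$ of mass $m$. Then $U(\cdot,t_n)\to\nu$ vaguely.

{\it The equation for $\nu$.} Choose $s_n'\in[s_n,s_n+1]$ at which \eqref{ode} holds and $\|\dot Y(s_n')\|^2\le g(s_n)+1/n$. Denote by $U_n$ the function \eqref{U} at these times. We have $\|Y(s_n')-Y(s_n)\|^2\le g(s_n)\to0$, so $U_n\to\nu$ vaguely as well. By \eqref{ode} and \eqref{Y}, the numbers $\cD(s_n')$ are bounded. Therefore \eqref{small} gives
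\begin{equation}\label{unif}
\iint_{\{|y-z|<\rho\}}\frac{U_n(y)U_n(z)}{|y-z|^{d-2}}\dd y\dd z\le C\rho^{a/2}\qquad\text{for }0<\rho\le1 .
\end{equation}
By lower semicontinuity the same bound holds for $\nu\otimes\nu$, the kernel being $+\infty$ on the diagonal. Summation over dyadic $\rho$ shows that
$$\iint|y-z|^{2-d-a/4}\dd\nu(y)\dd\nu(z)<\infty .$$
So $\nu$ has finite Newtonian energy. By Frostman's energy criterion, it vanishes on sets of Hausdorff dimension at most $d-2$.

Let $\zeta\in\mathcal C_c^\infty(\R^d;\R^d)$. At the time $s_n'$, apply \eqref{virial} to $\xi(x)=\ell\,\zeta((x-x_0)/\ell)$ and multiply by $\ell^{d-2}$. The result is
\begin{multline*}
\Big\langle\dot Y-\frac1dY,\ \zeta(Z)\Big\rangle=\ell^{d-2}\int U_n\,\nabla\cdot\zeta\dd y\\
-\frac1{2\sigma_d}\iint\frac{(y-z)\cdot(\zeta(y)-\zeta(z))}{|y-z|^d}\,U_n(y)U_n(z)\dd y\dd z .
\end{multline*}
By \eqref{Y}, \eqref{escape} and $\|\dot Y(s_n')\|\to0$, the left-hand side tends to $-\frac1d\int y\cdot\zeta\dd\nu$. The first term on the right tends to zero.

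In the double integral, the regions $|y-z|<\rho$ and $|y-z|>1/\rho$ contribute $O(\rho^{a/2})$ uniformly in $n$, by \eqref{unif} and the decay of the kernel. The same is true with $\nu$ in place of $U_n$. Multiply the kernel by a continuous cutoff function of $|y-z|$ which has compact support in $(0,\infty)$ and equals one on $[\rho,1/\rho]$. The product is continuous and has compact support in $\R^d\times\R^d$, so we may pass to the limit in its integral. Letting $n\to\infty$ and then $\rho\to0$, we obtain \eqref{central}. This proves (i), and the first assertion of (ii).

{\it Convergence of the energy.} Assume \eqref{q}. By \eqref{Dint}, the function $\omega^\beta(1+\cD)$ is integrable on $(s_*,\infty)$. Lemma \ref{mono} and the boundedness of $L$ then imply that $L$ has a finite limit $L_\infty$. Substituting $G=\dot Y-Y/d$ and $\|Y\|^2=2d(L-e)$ into the last equation of \eqref{ode}, we find
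$$\dot e+e=\frac2dL+\|\dot Y\|^2-\frac2d\langle\dot Y,Y\rangle .$$
The last two terms tend to zero in $L^1(s,s+1)$, because $g(s)\to0$. The variation of constants formula gives $e\to\frac2dL_\infty$. By \eqref{lot},
$$(T-t)^{\frac{d-2}d}E(t)=2e+2\ell^{d-2}S\longrightarrow\frac4dL_\infty,$$
which completes the proof.\qed

\end{document}
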